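# Sobolev mapping properties of averages over curves with torsion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all $1<p,q<\infty$ and $s$, endpoints included, for which averaging over a nondegenerate curve in $\mathbb R^d$ maps $L^p$ to $H^{s,q}$.

Let $\gamma$ be a smooth embedded curve in $\mathbb R^d$, $d\ge3$, with $\gamma',\dots,\gamma^{(d)}$ linearly independent at every point. Given a smooth cutoff $\phi\not\equiv0$, set
$$Tf(x)=\int f(x-\gamma(t))\,\phi(t)\,dt .$$
Write $H^{s,q}=\langle D\rangle^{-s}L^q(\mathbb R^d)$. This paper answers the question

$$\textit{For which }p,\ q,\ s\textit{ is }\ T:L^p\to H^{s,q}\ \textit{ bounded?}$$

Passing to the adjoint replaces $(p,q)$ by $(q',p')$, so we may assume $\frac1p+\frac1q\le1$.

Two cases have been studied extensively. The case $s=0$ is the $L^p$ improving problem of Oberlin [O], Christ [Ch] and Stovall [St]. For $p=q$, the condition $s\le\min\{\frac1p,\frac1d(\frac12+\frac1p)\}$ is necessary, by [OS] for the helix and [BGHS] in general. Oberlin, Smith and Sogge [OSS] proved for the helix that $T:L^4\to H^{1/6+\sigma,4}$ for some $\sigma>0$. The bound
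$$T:L^p\to H^{1/p,p},\qquad 2(d-1)<p<\infty,$$
is due to Pramanik and Seeger [PS] together with [BD] for $d=3$, to [BGHS] for $d=4$, and to Ko, Lee and Oh [KLO] for all $d$. We combine decoupling with the multilinear Kakeya theorem to obtain the whole range.

**Theorem.** *Let $1<p,q<\infty$ and $\frac1p+\frac1q\le1$. Put $u=\frac dq-\frac{d-1}p$ and $h=\frac1p-\frac1q$. Then $T:L^p\to H^{s,q}$ if and only if $p\le q$ and*
$$s\le u,\qquad s\le\frac1d\Bigl(\frac12+u\Bigr),\qquad s\le\frac1k-\Bigl(d-\frac{k-1}2\Bigr)h\quad(3\le k\le d).\tag1$$

For the helix, and every other curve with torsion in $\mathbb R^3$, the theorem gives
$$T:L^p\to H^{\frac14,q}\qquad\text{for}\quad \tfrac83\le p\le4,\quad \tfrac3q=\tfrac2p+\tfrac14 .$$
At one end this is the estimate of [OSS] with the optimal $\sigma=\frac1{12}$. At the other end it is $T:L^{8/3}\to H^{1/4,3}$, where interpolating the diagonal bounds with Oberlin's $L^2\to L^3$ bound gives only $s<\frac5{24}$. The region (1) has such an off-diagonal vertex in every dimension. To our knowledge the estimate there is new even with a loss of $\epsilon$ derivatives.

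Several ideas are borrowed. Lemma 3 is a version of the refined decoupling of [GIOW], with the iteration of [PS]; see [GOS] for a related plank estimate. Lemma 5 uses the high-low method of [GWZ] and [GMW]. Gressman [Gr] derived $L^p$ improving bounds from multilinear Kakeya inequalities, as we do in Lemma 4. The summation over scales on the diagonal is in the spirit of [PRS]. Decoupling without $\epsilon$ loss was recently obtained for the parabola [Du]; we do not use that result.

Throughout, $n=d-1$, $N=nd/2$ and $s_0=1/(2n)$.

We first check necessity. Translation invariance forces $p\le q$. Work on an interval where $\phi\ne0$, and let $\widehat\psi\ge0$ be a suitable bump supported away from the origin. If $f=\psi(\lambda\,\cdot)$, then $|Tf|\gtrsim\lambda^{-1}$ on a tube of measure $\sim\lambda^{-n}$ about the curve. The dual bound $L^{q'}\to H^{s,p'}$ then gives $s\le u$.

Next let $A_te_j=\delta^{\min(j,k)}\gamma^{(j)}(t)$ and $f_t(x)=\psi(A_t^{-1}(x+\gamma(t)))$, with $\widehat\psi$ supported near $e_k$. The spectrum of $f_t$ lies where $|\xi|\sim\delta^{-k}$. As $\delta\to0$,
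$$\delta^{-1}Tf_t(A_tz)\to\phi(t)\int\psi\bigl(z-(v,\dots,v^k/k!,0,\dots,0)\bigr)\,dv .$$
The limit is not identically zero, because $\int e^{-iv^k}dv\ne0$. Hence $\delta^{1-ks}\lesssim|\det A_t|^h$, which is the third condition in (1).

Finally take $k=d$ and $f=\sum\pm f_t(\cdot-z)$. Here $t$ runs over $\sim\delta^{-1}$ points that are $\delta$-separated, and $z\in A_t\mathbb Z^d$, $|z|\le\delta$. Then $\|f\|_p\lesssim\delta^{n/p}$, while for some choice of signs $\int_{|x|\le C\delta}|Tf|^2\gtrsim\delta^{d+1}$. Since $q\ge2$, we get $\|Tf\|_q\gtrsim\delta^{1/2+d/q}$, and the second condition follows.

We turn to sufficiency. After localizing, rescaling and reparametrizing, we may assume that $\gamma$ is defined on $[-2,3]$, has first coordinate $t$, and is close in $C^d$ to $(t,t^2/2,\dots,t^d/d!)$, and that $\phi$ is supported in $(0,1)$. Define
$$p_*=\frac{2(d+1)}3,\qquad \frac1{q_*}=\frac1{2n}+\frac{d-2}{d(d+1)} .$$
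The theorem will follow from
$$T:L^{2n}\to H^{s_0,2n},\qquad T:L^{p_*}\to H^{s_0,q_*}.\tag2$$

To see this, argue by induction on $d$. In the $(\frac1p,\frac1q)$ plane let $P_0$ and $P_*$ be the two points in (2), let $O=(\frac12,\frac12)$, and let $C_k=\bigl(\frac2{k+1},\frac{2(k-1)}{k(k+1)}\bigr)$. For $2\le k\le n$, averaging over the projection of $\gamma$ to $\mathbb R^k$ is bounded from $L^p$ to $L^q$ at $C_k$. This is classical for $k=2$, and is part of the theorem in dimension $k$ otherwise. Minkowski's inequality and fractional integration in the last $d-k$ variables give $T:L^p\to H^{s,q}$ at $C_k$ with $s=-(d-k)h=u$.

Hence $s=u$ is attained along the broken line through
$$(0,0),\ P_0,\ P_*,\ C_n,\dots,C_2,\ (1,0).$$
The first segment is the result of [KLO]. On the last, interpolate with the bound $O(\lambda^n)$ for the kernel at frequency $\lambda$, and use Littlewood–Paley theory with $p\le2\le q$. Sobolev embedding gives $s=u$ below the line as well.

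Van der Corput's lemma gives $s=1/d$ at $O$, so $s=\frac1d(\frac12+u)$ is attained on the triangle $OP_0P_*$. On each segment of the broken line $O,P_*,C_n,\dots,C_2$, the exponent obtained equals one of the functions of $h$ in (1). Interpolating each such point with its dual, which has the same $h$, covers the remaining exponents.

To prove (2) we fix some notation. Divided differences show that
$$|\det(\gamma'(t_1),\dots,\gamma'(t_d))|\gtrsim\prod_{i<j}|t_i-t_j|.\tag3$$
Put $\xi_j(t)=\gamma^{(j)}(t)\cdot\xi$. For bounded $v$,
$$\sigma^{j-1}\xi_j(t+\sigma v)=\sum_{i=j}^d\frac{v^{i-j}}{(i-j)!}\,\sigma^{i-1}\xi_i(t)+O(\sigma^d|\xi|).\tag4$$
For $j\ge2$, $\xi_j(t)$ depends only on the last $n$ coordinates $\xi'$ of $\xi$, and $|\xi|$ may be replaced in (4) by $|\xi'|\sim\max_{i\ge2}|\xi_i(t)|$.

The letters $I,J,\tau$ denote dyadic subintervals of $[0,1]$, and $t_I$ is the left endpoint of $I$. Define
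$$\Lambda_Ie_j=|I|^{j-1}\gamma^{(j)}(t_I),\qquad \gamma_I(v)=(|I|\Lambda_I)^{-1}\bigl(\gamma(t_I+|I|v)-\gamma(t_I)\bigr).$$
The curves $\gamma_I$ have first coordinate $v$, and are uniformly smooth and nondegenerate. Let
$$\Omega_I=\Bigl\{\xi:\ \max_{j\ge1}|I|^{j-1}|\xi_j(t_I)|\le C,\quad |I|+\max_{j\ge3}|I|^{j-1}|\xi_j(t_I)|\ge C^{-1}\Bigr\}.$$
The constant $C$ will be enlarged finitely many times.

Let $w=c(1+|x|)^{-2d}$ have integral 1. For a matrix or scalar $L$, let $w_L$ be the $L^1$ normalized version of $w(L^{-1}x)$. Duality with the maximal theorem gives, for $g_i\ge0$, $\rho_i>0$, and uniformly in $L$,
$$\Bigl\|\sum g_i*w_{\rho_iL}\Bigr\|_a\lesssim\Bigl\|\sum g_i\Bigr\|_a,\qquad1\le a<\infty.\tag5$$

**Lemma 1.** *Given $\xi$, $\rho>0$ and $e\in\{0,1\}$, there are $O(1)$ intervals $I$ with*
$$\max_{j\ge2}|I|^{j-1+e}|\xi_j(t_I)|\sim\max_{j\ge3}|I|^{j-1+e}|\xi_j(t_I)|\sim\rho .$$

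*Proof.* Cover $[0,1]$ by $O(1)$ intervals, on the double of each of which $|\xi_k|\sim|\xi'|$ for some $k\ge2$. By Rolle's theorem, $\xi_2,\dots,\xi_k$ have $O(1)$ zeros there.

Suppose that $I$ is short and that no zero lies within $D|I|$ of $t_I$. If $|\xi_{j+1}|$ is comparable to $|\xi_{j+1}(t_I)|$ on an interval $H$ centered at $t_I$, and $\xi_j$ has no zero in $H$, then $|\xi_j(t_I)|\gtrsim|H||\xi_{j+1}(t_I)|$. Consequently $|\xi_j|\sim|\xi_j(t_I)|$ on $cH$. Descending from $j=k-1$, we find
$$\max_{j\ge3}|I|^{j-1}|\xi_j(t_I)|\lesssim(D^{-1}+|I|)\,|I|\,|\xi_2(t_I)| .$$
For large $D$ this contradicts the hypothesis.

So $I$ lies within $O(|I|)$ of a zero $z$. By (4), $\max_{j\ge2}|I|^{j-1+e}|\xi_j(z)|\sim\rho$, which determines $|I|$ up to a bounded factor. ∎

It follows that $\bigcup\Omega_I$ meets each line parallel to $e_1$ in a set of bounded measure, and that the sets $\Omega_I+B(0,|I|^{-1})$ have bounded overlap. Local $L^2$ orthogonality then gives
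$$\Bigl|\sum_{|I|\le\rho}F_I\Bigr|^2*w_\rho\lesssim\sum_{|I|\le\rho}|F_I|^2*w_\rho\qquad\text{if }\operatorname{supp}\widehat F_I\subset\Omega_I.\tag6$$

We now decompose $T$. Take $\chi\in C_c^\infty(-2,2)$ equal to 1 on $[-1,1]$, and put $\chi_1=\chi-\chi(2\,\cdot)$. For each dyadic $\delta\le1$ let $\{\chi_I\}_{|I|=\delta}$ be a partition of unity adapted to the triples $3I$. Set
$$\mu_\delta^2=1+\sum_{j\ge1}\delta^{2j}\xi_j(t)^2,\qquad Z_\delta=\frac{\sum_{j\ge3}\delta^{2j}\xi_j(t)^2}{1+\delta^2\xi_1(t)^2+\delta^4\xi_2(t)^2}.$$
For $|I|=\delta$ and dyadic $r\le\delta$, define $T_{r,I}$ by the multiplier
$$\widehat T_{r,I}(\xi)=\int e^{-i\gamma(t)\cdot\xi}\,\phi(t)\,\chi_I(t)\,\bigl[\chi(Z_\delta)-\chi(Z_{2\delta})\bigr]\,\chi_1(r\mu_\delta/\delta)\,dt,$$
omitting $\chi(Z_{2\delta})$ when $\delta=1$. Then $T=\sum T_{r,I}$. Put $V_{r,I}=|I|^{-1/2}T_{r,I}$.

Since $4Z_\delta\le Z_{2\delta}\le4^dZ_\delta$, on the support of the amplitude we have $Z_\delta\lesssim1$, and $Z_\delta\sim1$ if $\delta<1$. By (4), $\widehat T_{r,I}$ is supported in $r^{-1}\Omega_I\cap\{\langle\xi\rangle\gtrsim1/r\}$.

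**Lemma 2.** *We have*
$$\sum_{r,I}r^{-1}\|V_{r,I}f\|_2^2\lesssim\|f\|_2^2,\tag7$$
$$\sum_{I\subset J}|V_{r,I}f|^2*w_{\ell\Lambda_J}\lesssim\frac r\ell\,|J|\,\|f\|_\infty^2,\qquad r\le\ell\le|J|.\tag8$$

*Proof.* Put $t=t_I+\delta v$, $\zeta=r\Lambda_I^T\xi$, $\mu=\delta/r$ and $\zeta_j(v)=\gamma_I^{(j)}(v)\cdot\zeta$. In the variables $(v,\zeta)$ the amplitude is uniformly smooth with bounded support. On that support $\mu^{-1}+|\zeta_1(v)|+|\zeta_2(v)|\sim1$. The phase is $\mu\gamma_I(v)\cdot\zeta$ plus a constant. Van der Corput's lemma gives $|\widehat T_{r,I}|^2/(r\delta)\lesssim1$. This improves to $\mu^{-1}$ if $|\zeta_1(v)|\ge c$ throughout the support.

Fix $\xi$. There are $O(1)$ nonzero terms with $\delta\gtrsim1$. By Lemma 1 there are $O(1)$ others for each value of $\mu$. So it remains to count the terms with $\delta$ small, $\mu$ large, and $|\zeta_1(v)|<c$ somewhere on the support. For such a term, $\xi_1$ has a zero $z$ within $O(\delta)$ of $I$ at which
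$$r\delta|\xi_2(z)|\sim r\max_{j\ge3}\delta^{j-1}|\xi_j(z)|\sim1 .$$
Thus $z$ determines $\delta$ and $r$ up to bounded factors. By (3) there are at most $n$ zeros, and (7) follows.

For (8), rescale by $|J|\Lambda_J$ to reduce to $J=[0,1]$. It suffices to bound the average of $\sum_I|V_{r,I}f|^2$ over a ball $B$ of radius $\ell$. Write $f=f_0+f_1$, where $f_0$ is the restriction of $f$ to the $\ell$-neighborhood of $B-\gamma$. That set has measure $O(|B|/\ell)$, so (7) handles $f_0$.

For $f_1$, write
$$V_{r,I}f(x)=|I|^{-1/2}\int_{3I}\int k_t(y)f(x-\gamma(t)-r\Lambda_Iy)\,dy\,dt$$
with $k_t$ uniformly Schwartz. Since $r\le|I|$, the point $\gamma(t)+r\Lambda_Iy$ lies within $O(r|I|(1+|y|)^2)$ of the curve. Hence $|V_{r,I}f_1|\lesssim|I|^{3/2}(r/\ell)\|f\|_\infty$ on $B$. Now square and sum. ∎

For dyadic $\lambda\ge1$ let $P_\lambda$ have multiplier $\chi_1(\langle\xi\rangle/\lambda)(\langle\xi\rangle/\lambda)^{s_0}$. Its kernel is $O(w_{1/\lambda})$. Writing $\lambda=\nu r^{-1}|I|^{-n}$, we have
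$$\langle D\rangle^{s_0}T=\sum_{\nu\lesssim1}\nu^{s_0}\sum_rr^{-s_0}U_r,\qquad U_r=U_r^\nu=\sum_IP_{\nu r^{-1}|I|^{-n}}V_{r,I},$$
where $\nu$ is dyadic. So (2) follows if, for some $\kappa<s_0$ and both pairs $(p,q)$ in (2),
$$\Bigl\|\sum_rr^{-s_0}U_rf\Bigr\|_q\lesssim\nu^{-\kappa}\|f\|_p.\tag9$$
The values $\nu>1$ are treated like $\nu=1$, so we take $\nu\le1$.

We deduce (9) from a square function estimate. Consider a finite family of functions $F_I\in L^2$ with
$$\operatorname{supp}\widehat F_I\subset\Omega_I\cap\{\langle\xi\rangle\gtrsim\nu|I|^{-n}\}.\tag{10}$$
Set $Q=2n+1$, $b=Q^2$, and
$$A_J(x,t)=\sum_{t\in I\subset J}\frac{|F_I(x)|^2}{|I|},\qquad m_J=\iint(A_J+A_J^b)\,dx\,dt,\qquad S_J=\nu^\kappa\Bigl(\sum_\delta\Bigl|\sum_{I\subset J,\,|I|=\delta}F_I\Bigr|^2\Bigr)^{1/2}.$$
We drop the subscript when $J=[0,1]$. Note that $m_J$ is superadditive in $J$. Put $q_\circ=(N+d)/n$ and
$$\frac1{q_1}=\frac1Q+\frac1{q_\circ}\Bigl(\frac12-\frac1Q\Bigr).$$
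With $2n$ in place of $Q$ this formula gives $q_*$. Hence $q_*<q_1\le Q$.

**Proposition.** *There is $\kappa<s_0$ such that $\|S\|_q\lesssim m^{1/p}$ in each of the cases*

*(i) $2\le p=q<2n+\frac12$;*

*(ii) $\frac1p+Nh=\frac12$ and $2\le q<q_1$.*

Assume this for now. By Hölder's inequality the bound holds on the convex hull $\Delta$ of the two segments in the $(\frac1p,\frac1q)$ plane. The points $P_0$ and $P_*$ are interior to segments (i) and (ii) respectively.

Let $\mathcal D_r$ be the dyadic cubes of side $r$, and let $\|\cdot\|_{q,B}$ be the $L^q$ norm for normalized measure on $B$. We claim that on $\Delta$,
$$\sum_rr^n\sum_{B\in\mathcal D_r}\|U_rf\|_{q,B}^p\lesssim\nu^{-\kappa p}\|f\|_p^p.\tag{11}$$

First let $|f|\le1_E$. Fix $r$, write $g_I=|V_{r,I}f|^2$, and set
$$E_k=\sum_{I_1\supset\dots\supset I_k}|I_k|\int\prod_{i\le k}\frac{g_{I_i}}{|I_i|} .$$
The product $\Pi$ here is nonnegative and has spectrum in $\{|r\Lambda_{I_k}^T\xi|\lesssim1\}$. Hence $\Pi\lesssim\Pi*w_{r\Lambda_{I_k}}$, and (8) gives $E_{k+1}\lesssim E_k$. Therefore
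$$\iint\Bigl(\sum_{I\ni t}\frac{g_I}{|I|}\Bigr)^b\,dx\,dt\le b!\,E_b\lesssim\sum_I\|V_{r,I}f\|_2^2 .$$

Let $\psi_B$ be a Schwartz function adapted to $B\in\mathcal D_r$, with $|\psi_B|\ge1$ on $B$ and spectrum in $|\xi|\le1/r$. Apply the Proposition to
$$F_I(x)=(\psi_B\,P_{\nu r^{-1}|I|^{-n}}V_{r,I}f)(rx),$$
and call the corresponding quantity $m_{r,B}$. Different lengths $|I|$ correspond to different dyadic frequencies, so Littlewood–Paley theory gives $\|U_rf\|_{q,B}^p\lesssim\nu^{-\kappa p}m_{r,B}$. By (5), the preceding estimate, and (7),
$$\sum_rr^n\sum_Bm_{r,B}\lesssim\sum_{r,I}r^{-1}\|V_{r,I}f\|_2^2\lesssim|E| .$$

This is the restricted form of (11). The case $p=q=2$ of (11) follows directly from (7). At other points use real interpolation along the ray from $O$. The Lions–Peetre formula gives the target space $\ell^p(L^{q,p})$, which embeds in $\ell^p(L^q)$ since $p\le q$. This proves (11).

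We now prove (9), normalizing $\nu^{-\kappa}\|f\|_p=1$. First let $(p,q)=(p_*,q_*)$.

By the first consequence of Lemma 1, Cauchy–Schwarz and Plancherel, the $L^2$ case of (11) holds with the normalized $L^\infty_{x_1}L^2_{x'}$ norm on $B$. Interpolate this with a point of segment (ii) beyond $P_*$. We obtain (11) for $p=p_*$ with the norm of $L^{\bar q}_{x_1}L^{q}_{x'}$, for some $\bar q>q$.

Let $\Phi_r(x_1)=r^{-s_0}\|U_rf(x_1,\cdot)\|_q$. Since $\frac dq-\frac np=s_0$, Hölder's and Minkowski's inequalities give
$$\|\Phi_r\|_a\le r^{1/a-1/q}c_r\quad(p\le a\le\bar q),\qquad\sum c_r^p\lesssim1 .$$
As $p<q<\bar q$, the $J$-method of real interpolation yields $\|\sum\Phi_r\|_q\lesssim\|c\|_{\ell^q}\lesssim1$, which is (9).

Next let $p=q=2n$, and put $u_r=r^{-s_0}|U_rf|$. By (11), for $\bar q$ slightly larger than $q$,
$$\sum_r\sum_{B\in\mathcal D_r}|B|\,\|u_r\|_{\bar q,B}^q\lesssim1,$$
and in particular $\sum\|u_r\|_q^q\lesssim1$. If $B\in\mathcal D_{2^kr}$ and $2^kr\le1$, then (6) and (8) give $\|U_rg\|_{2,B}\lesssim2^{-k/2}\|g\|_\infty$. Interpolation with (7) yields
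$$\sum_{r\le2^{-k}}\ \sum_{B\in\mathcal D_{2^kr}}|B|\,\|u_r\|_{2,B}^q\lesssim2^{-k(n-1)} .$$
The same sum with $\|u_r\|_{a,B}$, for any $2<a<q$, therefore also decays exponentially in $k$. Choose $\frac1a+\frac1{\bar q}=\frac1n$ and apply Hölder's inequality on each cube. This gives $\sum_r\|u_ru_{2^kr}\|_n^n\lesssim2^{-ck}$. Expanding the $2n$-th power according to the smallest and largest scale,
$$\int\Bigl(\sum u_r\Bigr)^{2n}\lesssim\sum_{k,r}\|u_ru_{2^kr}\|_n\Bigl(\sum_{j=0}^k\|u_{2^jr}\|_{2n}\Bigr)^{2n-2}\lesssim\sum_k2^{-ck/n}(k+1)^{2n}\lesssim1 .$$

Only the Proposition remains to be proved. We use the decoupling theorem of [BD] and [BDG] in the following form. Divide a unit arc of $(v,\dots,v^l/l!)$ into $K$ equal parameter intervals, and let $f_i$ have spectrum in the $K^{-l}$-neighborhood of the $i$-th piece. Then
$$\Bigl\|\sum f_i\Bigr\|_Q\le C_\epsilon K^{\epsilon+\varepsilon_l}\Bigl(\sum\|f_i\|_Q^2\Bigr)^{1/2},\qquad \varepsilon_l=\max\Bigl\{0,\frac12-\frac{l(l+1)}{2Q}\Bigr\}.$$
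By Fubini's theorem, extra variables may be added. Since $Q<3n$, there is $0<\kappa_0<s_0$ such that $\varepsilon_{k-1}\le\kappa_0(d-k)$ for $3\le k\le d$. Fix $\kappa\in(\kappa_0,s_0)$.

**Lemma 3.** *Given $\epsilon>0$ and $\delta$, there are densities $\omega_I$, $|I|=\delta$, each an average of functions $w_L$ with $\|L^{-1}\|\lesssim\delta^{-n}$, with the following property. If (10) holds, then*
$$\int\Bigl|\sum_{|I|=\delta}F_I\Bigr|^Q\Bigl(\sum_{|I|=\delta}|F_I|^2*\omega_I\Bigr)^{1-Q/2}\lesssim_\epsilon\delta^{-\epsilon}\nu^{-\kappa_0Q}\sum_{|I|=\delta}\|F_I\|_2^2.\tag{12}$$

*Proof.* We may assume $\delta$ is small. Let $K$ be a large dyadic constant and $\eta=cK^{-d}$. For $j\ge3$, smoothly localize $z_j=\delta^{j-1}\xi_j(t_I)$ either to $|z_j-c_j|\le\eta|c_j|$ with $\delta^d\le|c_j|\lesssim1$, or to $|z_j|\le2c_j$ with $c_j=\delta^d$. Put $c_1=c_2=1$. This splits each $F_I$ into $O_K(|\log\delta|^d)$ classes.

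For each class define $L_Ie_j=(\eta|c_j|)^{-1}\Lambda_Ie_j$, and let $\omega_I$ be the average of $w_{L_I}$ over the classes. It suffices to treat one nonzero class $f_I$, with the weights $\alpha_I=|F_I|^2*w_{L_I}$. Note that $|f_I|^2\lesssim_K\alpha_I$ and $\max_{j\ge3}|c_j|\sim1$. Write $f_J$ and $\alpha_J$ for the sums over $I\subset J$.

For $\delta\le\sigma\le1$ let $\rho(\sigma)=\max_{j\ge3}|c_j|(\sigma/\delta)^{j-1}$. Call $\sigma$ good if $K\delta\le\sigma\le\eta$ and all but one of the $d$ numbers $|c_j|(\sigma/\delta)^{j-1}$ are at most $\eta\rho(\sigma)$. All but $O_K(1)$ dyadic scales are good. At a good scale the remaining index $k$ is at least 3, and $z_k=c_k(1+O(\eta))$.

Let $|J|=\sigma$ be good, and use the frequency variable $\zeta=\pm\Lambda_J^T\xi/\rho(\sigma)$, with the sign of $c_k$. By (4), on the spectrum of $f_I$ with $I\subset J$,
$$(\zeta_{k-1},\dots,\zeta_1)=\bigl(v,\dots,v^{k-1}/(k-1)!\bigr)+O(\eta),\qquad v=(t_J-t_I)/\sigma .$$
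Also by (4), $\|L_I^{-1}\Lambda_J\|\lesssim\eta\rho(\sigma)$. So in the dual variable, $\alpha_I(y+y')\lesssim(1+\eta|y'|)^{2d}\alpha_I(y)$.

Decouple into the subintervals $J'$ of length $\sigma/K$ on each cube of side $1/\eta$, localizing by Schwartz functions with spectrum in $|\zeta|\le\eta$. Freeze the weights at the center of the cube, and use
$$\Bigl(\sum a_{J'}^2\Bigr)^{Q/2}\le\Bigl(\sum\alpha_{J'}\Bigr)^{Q/2-1}\sum a_{J'}^Q\,\alpha_{J'}^{1-Q/2}.$$
Summing over the cubes gives, with $C_\epsilon$ independent of $K$,
$$\int|f_J|^Q\alpha_J^{1-Q/2}\le C_\epsilon K^{Q\epsilon+Q\kappa_0(d-k)}\sum_{J'}\int|f_{J'}|^Q\alpha_{J'}^{1-Q/2}.$$
At the other scales, Cauchy–Schwarz gives this with constant $K^Q$.

Iterate from $\sigma=1$ to $\sigma=\delta$. The quantity $\sigma^{-n}\rho(\sigma)$ never decreases along the way, and grows by at least $K^{d-k}$ at a good step. It starts at $\rho(1)\gtrsim\nu\delta^{-n}$, by (10), and ends at $O(\delta^{-n})$. So the product of the factors $K^{d-k}$ is $O(1/\nu)$. Taking $K$ large gives (12). ∎

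Call $W\ge0$ on $\mathbb R^d\times J$ *admissible* if it is a step function of $t$, each $W(\cdot,t)$ has spectrum in $\{|\xi_1(t)|\le C\}$, and $\iint(W+W^b)\lesssim m_J$. We write $G=\int_JW\,dt$.

**Lemma 4.** *If $W$ is admissible, then*
$$\int\Bigl(\int_{J^d}\prod_iW(x,t_i)\prod_{i<j}|t_i-t_j|\,dt\Bigr)^{1/n}dx\lesssim m_J^{d/n},\tag{13}$$
$$\int G^{q_\circ}\lesssim m_J^{d/n}.\tag{14}$$

*Proof.* The endpoint multilinear Kakeya theorem ([Gu], [BG]; see [CV, Theorem 1]) states that for unit neighborhoods $\mathcal T$ of lines with directions $e_{\mathcal T}$, and $c_{\mathcal T}\ge0$,
$$\int\Bigl(\sum_{\mathcal T_1,\dots,\mathcal T_d}|\det(e_{\mathcal T_1},\dots,e_{\mathcal T_d})|\prod_ic_{\mathcal T_i}1_{\mathcal T_i}\Bigr)^{1/n}\lesssim\Bigl(\sum c_{\mathcal T}\Bigr)^{d/n}.$$
The spectral condition gives $W(x,t)\lesssim\int W(x+v\gamma'(t),t)\,dv$. Apply the theorem to thin tubes, pass to the limit, and use (3). This bounds the left side of (13) by $\|W\|_1^{d/n}$. The same argument applies to $W^b$.

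Let $W_0=W1_{W\le1}$, and for $j\ge1$ let $W_j=W1_{2^{j-1}<W\le2^j}\lesssim2^{-j(b-1)}W^b$. Put $G_j=\int W_j\,dt$. Choosing the $t_i$ successively at mutual distance at least $2^{-j}G_j/(4d)$ shows that the inner integral in (13) for $W_j$ is $\gtrsim G_j^d(2^{-j}G_j)^N$. Hence
$$\int G_j^{q_\circ}\lesssim2^{jN/n}\bigl(2^{-j(b-1)}m_J\bigr)^{d/n}.$$
Since $(b-1)d>N$, we may sum in $j$. ∎

Let $M$ be the least constant such that $\|S_J\|_4^4\le M|J|m_J$ for all $J$. It is finite because the family is finite.

For $I\subset J$, the substitution $F_I\mapsto|J|^{-1/2}F_I(\Lambda_Jx)$, $\gamma\mapsto\gamma_J$ takes $J$ to $[0,1]$ and preserves (10) up to constants. It multiplies $S_J$ by $|J|^{-1/2}$, $G$ by $|J|^{-1}$, and $m_J$ by $(|J||\det\Lambda_J|)^{-1}$. It does not increase $M$.

**Lemma 5.** *Given $J$, $K\ge1$ and $\epsilon>0$, there is an admissible $W$ such that for all $\alpha,\beta>0$,*
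$$|\{S_J>\alpha,\ G\le\beta\}|\lesssim_\epsilon\bigl(K^\epsilon\beta^{Q/2-1}\alpha^{-Q}+K^{-1}M|J|\beta^{-2}\bigr)m_J.\tag{15}$$

*Proof.* By rescaling we may take $J=[0,1]$. Let $R$ be dyadic and comparable to a large multiple of $(K/\nu)^{3n}$. We split $\nu^{-\kappa}S$ into $O(\log^2R)$ pieces. For each piece we construct an admissible $W$ and prove the bound
$$\bigl(R^{\epsilon}\nu^{-\kappa_0Q}\beta^{Q/2-1}\alpha^{-Q}+\nu^{-2}R^{-1/n}M\beta^{-2}\bigr)m$$
for the corresponding set, for arbitrarily small $\epsilon$. Since $\kappa>\kappa_0$, the average of these $W$ then satisfies (15).

Each scale $\delta>\nu/R$ is one piece. It is handled by Lemma 3, with $W=\delta^{-1}|F_I|^2*\omega_I$ for $t\in I$.

For $\delta\le\nu/R$, use the multipliers $\chi_1(\langle\xi\rangle/\lambda)$ with $\lambda=\nu'\delta^{-n}$, where $\nu\lesssim\nu'\lesssim1$ is dyadic. Fix $\nu'$, and restrict $\delta$ to a geometric progression of ratio $1/R$. This defines a piece $(\sum_\delta|f_\delta|^2)^{1/2}$, with $f_\delta=\sum_{|I|=\delta}f_I$. For $|\tau|=1/R$ let $f_{\delta,\tau}$ be the sum over $I\subset\tau$.

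On the spectrum of $f_I$ we have $|\xi_j(t_I)|\lesssim\lambda(\delta/\nu)^{d-j}$ and $|\xi_d(t_I)|\sim\lambda$. By (4), $f_{\delta,\tau}$ has spectrum in $\lambda R^{-n}\Omega_\tau$. Let $\omega_{\delta,\tau}$ be the $L^1$ normalized dilate of $\omega_\tau+w$ by $R^n/\lambda$, and put
$$g_\delta=\sum_\tau|f_{\delta,\tau}|^2*\omega_{\delta,\tau},\qquad g=\sum_\delta g_\delta,\qquad W=\sum_{I\ni t}|I|^{-1}|f_I|^2*\omega_{\delta,\tau}*w_{1/R}.$$
By (5), $W$ is admissible.

We first show that $g\lesssim G$ up to a small error. Split $g=g^{\rm lo}+g^{\rm hi}$ smoothly at frequency $R$. By (6), $|g^{\rm lo}|\lesssim g*w_{1/R}\lesssim G$.

For the high part, let $\zeta=\xi-\tilde\xi$, where $\xi,\tilde\xi$ lie in the spectra of $f_I,f_{\tilde I}$, and $I,\tilde I\subset\tau$ have length $\delta$. With $\ell=|t_I-t_{\tilde I}|$, (4) gives
$$|\gamma'(t_I)\cdot\zeta|\lesssim\lambda(\ell+\delta/\nu)^n .$$
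If $\ell\le C\delta/\nu$, this is $O(\nu^{-n})$. Otherwise $|\zeta|\gtrsim|\gamma^{(n)}(t_I)\cdot\zeta|\gtrsim\lambda\ell$, and it is $O(|\zeta|/R)$ because $n\ge2$. So if $|\zeta|\ge R$, then $|\gamma'(t)\cdot\zeta|\lesssim\nu^{-n}|\zeta|/R$ on all of $\tau$. By nondegeneracy, a given $\zeta$ has this property for $O(\nu^{-1}R^{1-1/n})$ intervals $\tau$. Plancherel's theorem, (5), and $4\kappa\le1$ now give
$$\|g^{\rm hi}\|_2^2\lesssim\nu^{-1}R^{1-1/n}\sum_\tau\nu^{-4\kappa}\|S_\tau\|_4^4\le\nu^{-2}R^{-1/n}Mm .$$

By Chebyshev's inequality it therefore suffices to show that, on $Y=\{g\le C\beta\}$,
$$\int_Y\Bigl(\sum_\delta|f_\delta|^2\Bigr)^{Q/2}\lesssim R^\epsilon\beta^{Q/2-1}m.\tag{16}$$
On each cube $B\in\mathcal D_{1/\lambda}$ meeting $Y$ put $X_\delta=\sup_B|f_\delta|^2$, and put $X_\delta=0$ elsewhere. The function $f_\delta$ has spectrum in $|\xi|\lesssim\lambda$, and $g_\delta(x+y)\lesssim(1+\lambda|y|)^{2d}g_\delta(x)$. Hence Lemma 3, dilated and with $\nu=1$, gives
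$$\int X_\delta^{Q/2}\lesssim\beta^{Q/2-1}\int|f_\delta|^Qg_\delta^{1-Q/2}\lesssim R^\epsilon\beta^{Q/2-1}\sum_\tau\|f_{\delta,\tau}\|_2^2 .$$

Let $X'_\delta$ be the conditional expectation of $X_\delta$ on $\mathcal D_{R^n/\lambda}$, which is the preceding generation in our progression. By (6), $X'_\delta\lesssim g_\delta$ everywhere. Given $x$, take the smallest $\delta$ with $X_\delta'(x)\neq0$. The cube of $\mathcal D_{R^n/\lambda}$ containing $x$ contains a point $y\in Y$, and the expectations at this and all coarser scales agree at $x$ and $y$. Thus $\sum X'_\delta\lesssim\beta$ everywhere. Also $\int\sum X'_\delta\lesssim\int g\lesssim m$. The Burkholder–Rosenthal inequality for nonnegative adapted sequences [Bu],
$$\int\Bigl(\sum X_\delta\Bigr)^{Q/2}\lesssim\int\Bigl(\sum X'_\delta\Bigr)^{Q/2}+\sum\int X_\delta^{Q/2},$$
now yields (16). ∎

We can now prove the Proposition. By orthogonality, $\|S\|_2^2\lesssim m$. For $\alpha\ge1$ apply (15) with $K=\alpha^Q$, $\beta=\alpha^{1/Q}$ and $\epsilon=Q^{-2}$. Since $|\{G>\beta\}|\lesssim\beta^{-b}m$,
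$$|\{S>\alpha\}|\lesssim\bigl(\alpha^{1/2-Q}+M\alpha^{-Q}\bigr)m.\tag{17}$$
As $Q\ge5$, it follows that $\|S\|_4^4\lesssim(\alpha_0^2+M/\alpha_0)m$ for every $\alpha_0\ge1$. The same holds for each rescaled family, so $M\lesssim\alpha_0^2+M/\alpha_0$. Taking $\alpha_0$ large gives $M\lesssim1$, and (17) proves (i).

For (ii), define $\sigma$ by $m=\sigma^{N+1}$. It suffices to prove, for large $H$, that
$$|\{S>H\sigma^{1/2}\}|\lesssim_\epsilon H^{\epsilon-q_1}\sigma^N.\tag{18}$$
Indeed, together with the $L^2$ bound this gives $\|S\|_q^q\lesssim\sigma^{q/2+N}=m^{q/p}$ for $2\le q<q_1$.

Let $\delta_0$ be the largest dyadic number not exceeding $\min(1,H^{4Q}\sigma)$. Consider a dyadic length $\theta\sigma\in(\delta_0,1]$, so that $\theta>H^{4Q}$. Call an interval $J$ of this length *large at $x$* if $S_J(x)>\theta^{-1/(4Q)}\sigma^{1/2}$.

Apply (15) to each such $J$ with $K=\theta^3$ and $\beta=\theta^{-1/2}\sigma$, obtaining weights $W_J$ with integrals $G_J$. Summing over $J$ shows that, outside a set of measure $O(\theta^{-1/4}\sigma^N)$, every large $J$ has $G_J>\beta$.

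If $2d$ intervals have $G_J(x)>\beta$, then $d$ of them are pairwise separated by $\theta\sigma$. By (13) for $\sum W_J$, this happens on a set of measure
$$\lesssim m^{d/n}\beta^{-d/n}(\theta\sigma)^{-N/n}=\theta^{(d/2-N)/n}\sigma^N\le\theta^{-1/4}\sigma^N .$$
Now sum over $\theta$. Outside a set of measure $O(H^{-Q}\sigma^N)$, there are fewer than $2d$ large intervals of each length above $\delta_0$.

If $J',J''$ are the halves of $J$, then $S_J\le S_{J'}+S_{J''}+|F_J|$. Bernstein's inequality gives $|F_J|^2\lesssim|J|^{-N}m=\theta^{-N}\sigma$. Starting from $[0,1]$, keep halving intervals as long as they are large at $x$ and longer than $\delta_0$. At most $4d$ intervals of each length occur. Summing a geometric series in $\theta$, we obtain outside the exceptional set
$$S(x)\le4d\max_{|J|=\delta_0}S_J(x)+C\sigma^{1/2}.$$

Finally apply (15) and (14) to the intervals of length $\delta_0$, with $\alpha=H\sigma^{1/2}/(8d)$, $\beta=H^{q_1/q_\circ}\sigma$ and $K=H^{5Q}$. Since $\sum m_J\le m$,
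$$\sum_{|J|=\delta_0}|\{S_J>\alpha\}|\lesssim\beta^{-q_\circ}m^{d/n}+K^\epsilon\beta^{Q/2-1}\alpha^{-Q}m+K^{-1}\delta_0\beta^{-2}m\lesssim H^{5Q\epsilon-q_1}\sigma^N .$$
This proves (18), and with it the Proposition and the Theorem. ∎
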